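\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathbf D}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\Vb}{\overline V}
\newcommand{\one}{\mathbf 1}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\eps}{\varepsilon}

\title{The number of trees in the free spanning forest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
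We determine the number of trees in the free spanning forest of an arbitrary connected, locally finite, infinite network in terms of the random walk reflected at its Kuramochi boundary. If the loop-erased walk exits to the boundary with a purely atomic law, the number is $1+\sum_\xi(\kappa(\xi)-1)$, where $\kappa(\xi)$ is the largest number of independent walks that can avoid one another until they reach the boundary point $\xi$. Otherwise the number is infinite. When finite, it is also the dimension of an explicit space of bounded harmonic functions. This is the free counterpart of the formula of Benjamini, Lyons, Peres, and Schramm for the wired forest. As an application, the free forest of every stationary random network has one tree or infinitely many. In particular this holds on every transitive network, unimodular or not, which answers \cite[Question~15.6]{BLPS}.
\end{abstract}

\section{Introduction}
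Throughout, $G=(V,E,c)$ is an infinite network that is connected and locally finite, and $\pi(x)$ is the total conductance of the edges at $x$. Exhaust $G$ by finite connected subgraphs, and in each of them sample a spanning tree weighted by the product of its conductances. The weak limit is the \textbf{free spanning forest} (FSF). If the complement of each subgraph is first collapsed to a single vertex, the limit is the \textbf{wired spanning forest} (WSF). Our subject is the number $N$ of trees in the FSF. Deleting loops and merging parallel edges does not change $N$, so we assume that $G$ is simple.

Pemantle \cite{Pemantle} discovered that the forest of $\mathbb Z^d$ is a single tree exactly when $d\le4$. For the WSF, Benjamini, Lyons, Peres, and Schramm \cite[Theorem~9.4]{BLPS} extended this to a formula valid on every network: the number of trees is the largest $k$ such that $k$ independent random walks, suitably started, are disjoint with positive probability. When this number is finite, it equals the dimension of the space of bounded harmonic functions \cite[Section~9]{BLPS}. The proof combines Wilson's algorithm \cite{Wilson}, rooted at infinity, with the intersection theorem of Lyons, Peres, and Schramm \cite{LPS}.

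Much less has been known for the FSF. Only recently did Li and Yu \cite[Corollary~3.2]{LY} prove that $N$ is a.s.\ constant, using a zero--one law for swap-invariant events. They point out that their result does not identify the constant, and they announce separate work on that problem, which we have not seen. Hutchcroft and Nachmias \cite{HN} and Tim\'ar \cite{Timar} showed that $N\in\{1,\infty\}$ on unimodular transitive graphs, leaving the nonunimodular case of \cite[Question~15.6]{BLPS} open. Both values occur when the two forests differ: $N=1$ on proper plane graphs of bounded degree \cite{HNplanar}, while $N=\infty$ on certain products of a tree and a finite graph \cite{PT}. Closest to our method, Gwynne and Sung \cite{GS} constructed a random walk reflected off infinity. They showed that Wilson's algorithm with this walk generates the FSF on the event that it is connected, but not in general.

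In this paper we use the reflected walk to count the trees in all cases. A finite value of $N$ turns out to be a sum of contributions from finitely many deterministic points at infinity. Each contribution is given by intersections of walks, as in the wired case.

\medskip

To state the result we need some notation. Let
\[
\En(f,g)=\sum_{xy\in E}c(x,y)\bigl(f(x)-f(y)\bigr)\bigl(g(x)-g(y)\bigr),\qquad
\D=\{f:V\to\RR:\ \En(f,f)<\infty\}.
\]
For finite nonempty $A\subset V$, an \textbf{$A$-potential} is a function that minimizes the energy among all functions with the same values on $A$. Fix $o\in V$. Let $g_x\in\D$ be the voltage of the unit free current from $x$ to $o$, so that $g_x(o)=0$ and $\En(g_x,f)=f(x)-f(o)$ for $f\in\D$. Each $g_x$ is bounded. The \textbf{Kuramochi compactification} $\Vb=V\cup\partial V$ is the smallest compactification of $V$ to which every $g_x$ extends continuously \cite{MY,Kasue}. It is metrizable.

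The \textbf{reflected walk} is the recurrent Markov process on $\Vb$ associated with $(\En,\D)$; see Section~\ref{sec:proof}. It moves like the network random walk, but is sped up so that it may reach $\partial V$ and come back. Run it from a vertex $x$ until it hits a vertex $y$. Put $\gamma_0=x$, and while $\gamma_k\ne y$ let $\gamma_{k+1}$ be the neighbor to which the walk jumps when it leaves $\gamma_k$ for the last time. This simple path $\gamma^{x,y}$ either ends at $y$ or converges to a point of $\partial V$.

\begin{definition}\label{def:main}
The \textbf{exit measure} $\nu_{x,y}$ is the law of the limit point of $\gamma^{x,y}$ on the event that this path is infinite. It is a subprobability measure on $\partial V$, possibly zero.

For $\xi\in\partial V$, let $\kappa(\xi)$ be the supremum of all $k$ for which $k$ independent reflected walks, started at suitable vertices and stopped if they hit $\xi$, visit pairwise disjoint sets of vertices with positive probability. Set
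\[
\kappa(G)=1+\sum_{\xi\in\partial V}\bigl(\kappa(\xi)-1\bigr).
\]

Let $\HH(\xi)$ consist of the pointwise limits of uniformly bounded sequences $(h_j)$, where $h_j$ is an $A_j$-potential and every neighborhood of $\xi$ contains $A_j$ for all large $j$. Let $\HH$ be the span of the spaces $\HH(\xi)$. It is a space of bounded harmonic functions on $G$ that contains the constants.
\end{definition}

\begin{theorem}\label{thm:main}
Let $N$ be the number of trees in the FSF of a connected, locally finite, infinite network $G$.
\begin{enumerate}
\item[(i)] If every exit measure $\nu_{x,y}$ is purely atomic, then $N=\kappa(G)$. Otherwise $N=\infty$.
\item[(ii)] We always have $\dim\HH\le\kappa(G)\le N$. If $N<\infty$, the three numbers are equal.
\end{enumerate}
\end{theorem}

The zero measure counts as purely atomic. When the free and wired forests agree, (i) is the formula of \cite{BLPS}. The second alternative in (i) has no wired analogue, and it does occur with $\kappa(G)=1$; see Section~\ref{sec:applications}. The condition that separates the two alternatives involves a loop erasure, and we do not reduce it to intersections of unerased walks. It is nevertheless explicit in the network, since $\gamma^{x,y}$ is a Laplacian random walk (Remark~\ref{rem:laplacian}). Part (ii) is enough to exclude $1<N<\infty$ on all stationary random networks and on all planar graphs of bounded degree.

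\paragraph{Sketch of proof strategy.}
We treat boundary points of positive capacity as extra vertices. Wiring together a finite set $Z$ of ordinary or extra vertices lowers the subspace defining the FSF by $|Z|-1$ dimensions. By the codimension-one coupling of Lyons \cite{Lyons}, which is also the main tool of \cite{LY}, this adds exactly $|Z|-1$ trees. We can therefore root Wilson's algorithm at any such $Z$, and we run it on finite networks that reproduce the local law of the forest exactly. If loop erasures can exit in $m$ separate regions, a suitable $Z$ gives $N>m$. So when $N$ is finite, all exits occur at finitely many points. Once these points are taken as roots, no loop erasure is interrupted before its walk ends, and a version of the argument of \cite{LPS} counts the trees.

\section{Proof of the main theorem}\label{sec:proof}
We begin with the reflected walk and the finite networks on which Wilson's algorithm is run. We then prove the lower bounds on $N$, the upper bound, and finally the statement about harmonic functions. By \cite[Corollary~3.2]{LY}, we may regard $N$ as a deterministic element of $\{1,2,\dots,\infty\}$.

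\paragraph{The reflected walk.}
With the inner product $\En(f,g)+f(o)g(o)$, the space $\D$ is a Hilbert space in which $1$ and the functions $g_x$ span a dense subspace. This span contains each $\one_y$, because $\En(\one_y,\cdot)$ is a finite combination of evaluations. Hence every vertex is an isolated point of $\Vb$.

Choose weights $\mathfrak m(x)>0$ with $\sum_x\mathfrak m(x)(1+g_x(x))<\infty$, and put $\mathfrak m(\partial V)=0$. Since $(f(x)-f(o))^2\le g_x(x)\En(f,f)$, the space $\D$ embeds continuously in $L^2(\Vb,\mathfrak m)$. The algebra $\D\cap C(\Vb)$ is dense in $\D$, and it is dense in $C(\Vb)$ by the Stone--Weierstrass theorem. Thus $(\En,\D)$ is a regular Dirichlet form. It is irreducible and recurrent, and its jumping measure is carried by the edges of $G$. The reflected walk $X$ is its Hunt process; the choice of $\mathfrak m$ affects only the speed. This construction goes back to Fukushima \cite{Fukushima}. It gives a version of the walk in \cite{GS} that also records its position at infinity.

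Call a point of $\partial V$ an \textbf{ideal vertex} if it has positive capacity, and let $V^*$ be the set of all vertices and ideal vertices. For $\xi\in V^*$, evaluation at $\xi$ extends from $\D\cap C(\Vb)$ to a continuous functional $f\mapsto f(\xi)$ on $\D$, namely the value of the quasi-continuous version. Write $\tau_B=\inf\{t\ge0:X_t\in B\}$. We need only the following standard facts.

\begin{theorem}[Theorems 4.2.1, 4.6.5, 4.7.1, 5.3.1 and 7.2.1 of \cite{FOT}]\label{thm:walk}
The process $X$ is strong Markov, has infinite lifetime, and is right-continuous with left limits. Moreover:
\begin{enumerate}
\item[(a)] Started at a vertex, $X$ a.s.\ jumps only between neighboring vertices and is in $V$ at all rational times.
\item[(b)] Started at a vertex, $X$ hits a given point of $\Vb$ with probability one if the point is in $V^*$, and with probability zero otherwise.
\item[(c)] Let $B\subset V^*$ be finite and nonempty, and let $\varphi:B\to\RR$. Then $H_B\varphi(x):=\EE_x\varphi(X_{\tau_B})$, $x\in V^*$, is the unique element of $\D$ that equals $\varphi$ on $B$ and is $\En$-orthogonal to all $f\in\D$ vanishing on $B$. Equivalently, it is the extension of $\varphi$ of least energy.
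\end{enumerate}
\end{theorem}

By (a), $X$ is continuous at $t$ whenever $X_t$ or $X_{t-}$ lies in $\partial V$. Since vertices are isolated, each range $X[s,t]$ is compact, and each vertex is visited finitely often in bounded time.

Let $T=\tau_B$ for a finite nonempty $B\subset V^*$. We define the loop erasure $\gamma=\LE(X[0,T])$ as in \cite{GS}. Put $\gamma_0=X_0\in V$. If $\gamma_k\neq X_T$, let $t_k$ be the time of the last departure from $\gamma_k$ in $[0,T]$, and put $\gamma_{k+1}=X_{t_k}$. If $\gamma$ is infinite, then $t_k\uparrow t_\infty\le T$ and $\gamma_k\to X_{t_\infty}\in\partial V$. We say that $\gamma$ is \textbf{interrupted} at $X_{t_\infty}$ if $t_\infty<T$. When $X_T\in V$, every infinite loop erasure is interrupted.

\begin{lemma}\label{lem:local}
Let $U\subset\Vb$ be open, and suppose that $\LE(X[0,T])$ is interrupted at a point of $U$ with positive probability. Then there are vertices $a\ne b$ such that
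\[
\PP_a\bigl(X[0,\tau_b]\subset U\text{ and }\LE(X[0,\tau_b])\text{ is infinite}\bigr)>0.
\]
In particular, $\nu_{a,b}(U)>0$.
\end{lemma}

\begin{proof}
On the given event, choose $\eps>0$ with $t_\infty+\eps<T$ and $X[t_\infty-\eps,t_\infty+\eps]\subset U$. Choose a vertex $b$ visited during $(t_\infty,t_\infty+\eps)$. Let $s$ be a rational time in the last visit to $\gamma_k$. By continuity at $t_\infty$, for large $k$ we have $s>t_\infty-\eps$ and $b\notin X[s,t_\infty]$. The path from time $s$ until its next visit to $b$ then stays in $U$ and has loop erasure $(\gamma_k,\gamma_{k+1},\dots)$. There are countably many choices of $(s,X_s,b)$, so the Markov property at a fixed $s$ finishes the proof.
\end{proof}

\paragraph{Finite networks.}
Let $B\subset V^*$ be finite with $|B|\ge2$, and start $X$ at a vertex of $B$. The \textbf{watched walk} $X^B$ lists the successive points of $B$ hit by $X$, ignoring returns to the current point. It makes finitely many steps in bounded time. Call a step \emph{real} if $X$ reaches the new point by a jump from the old one, and \emph{virtual} otherwise. Traces on finite sets are classical; they underlie the construction in \cite{GS}, and Cao \cite{Cao} used them to study loop erasure.

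\begin{lemma}\label{lem:trace}
There is a finite connected network $G_B$ with vertex set $B$ and energy form $\En_B(\varphi,\psi)=\En(H_B\varphi,H_B\psi)$, whose edges are of two types. The real edges are the edges of $G$ with both endpoints in $B$, with their original conductances; the others are called virtual. The watched walk, with the types of its steps, is the random walk on $G_B$.
\end{lemma}

\begin{proof}
Put $c_B(x,y)=-\En_B(\one_x,\one_y)$ for $x\ne y$, and $\pi_B(x)=\En_B(\one_x,\one_x)$. The form $\En_B$ vanishes exactly on constants. So $\pi_B(x)=\sum_{y\neq x}c_B(x,y)>0$, and $\En_B$ is the energy form of the weights $c_B$. The function $u=H_{B\setminus\{x\}}\one_y$ equals $H_B(\one_y+u(x)\one_x)$ and is orthogonal to $H_B\one_x$. Hence the probability that $X^B$ steps from $x$ to $y$ is
\[
u(x)=c_B(x,y)/\pi_B(x).
\]
In particular $c_B\ge0$, and these weights define a connected network. If $B$ contains $x\in V$ and all its neighbors, then $H_B\one_x=\one_x$. This shows that $X$ jumps from $x$ to $y$ with probability $c(x,y)/\pi(x)$.

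For general $B$ and $x\in B\cap V$, the function $\one_x-H_B\one_x$ vanishes on $B$, so
\[
\pi_B(x)=\En(H_B\one_x,\one_x)=\sum_zc(x,z)\bigl(1-H_B\one_x(z)\bigr).
\]
The number of departures from $x$ up to the hitting time of $B\setminus\{x\}$ is therefore geometric with mean $\pi(x)/\pi_B(x)$. A real step from $x$ to $y$ thus has probability $c(x,y)/\pi_B(x)$. It follows that $c_B\ge c$, where $c=0$ on pairs that are not edges of $G$. We give the virtual edge $xy$ the conductance $c_B(x,y)-c(x,y)$, omitting it if this is zero.
\end{proof}

\begin{remark}\label{rem:LE}
Suppose that $X_T\in B$, and let $\gamma=\LE(X[0,T])$. Both loop erasures follow last departures. So if $\gamma_0,\dots,\gamma_k\in B$, the loop erasure of $X^B$ up to time $T$ begins with $\gamma_0,\dots,\gamma_k$ along real edges, and any further points of it lie in $X[t_k,T]$. If in addition $\gamma_{k+1}\notin B$, its next edge is virtual.
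\end{remark}

\begin{remark}\label{rem:laplacian}
For large $B$, the Laplacian description of loop-erased walk on a finite network \cite{Lawler} now gives the following. Given $\gamma_0,\dots,\gamma_k$, the path $\gamma^{x,y}$ steps to $z$ with probability proportional to $c(\gamma_k,z)u(z)$, where $u$ is the function of least energy that vanishes on $\gamma_0,\dots,\gamma_k$ and equals $1$ at $y$.
\end{remark}

Orient the edges arbitrarily. For $e=(x,y)$ put $df(e)=f(x)-f(y)$ and $\nabla f(e)=c(e)df(e)$. For a closed subspace $H\subset\ell^2(E,c^{-1})$, let $\PP^H$ be the determinantal measure whose kernel is the orthogonal projection onto $H$. The FSF has law $\PP^{\nabla\D}$ \cite[Section~7]{BLPS}.

\begin{theorem}[Proposition 10.3 of \cite{Lyons}]\label{thm:coupling}
If $H_1\subset H_2$ are closed subspaces and $H_1$ has codimension one in $H_2$, then samples of $\PP^{H_1}$ and $\PP^{H_2}$ can be coupled so that a.s.\ the second is the first with exactly one element added.
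\end{theorem}

For finite nonempty $Z\subset V^*$, let $\D_Z=\{f\in\D:f|_Z=0\}$, and let $F_Z$ have law $\PP^{\nabla\D_Z}$. If $|Z|=1$, this is the FSF. For $B\supset Z$, let $T_{B,Z}$ be the weighted spanning tree of $G_B$ with $Z$ wired to one vertex. We view it as a spanning forest of $G_B$ with one tree for each point of $Z$.

\begin{lemma}\label{lem:wiring}
The real edges of $T_{B,Z}$ have the same law as the edges of $F_Z$ with both endpoints in $B$. The graph $(V,F_Z)$ a.s.\ has $N+|Z|-1$ components.
\end{lemma}

\begin{proof}
For a real edge $e$, let $v_e:B\to\RR$ vanish on $Z$ and satisfy $\En_B(v_e,\varphi)=d\varphi(e)$ for all $\varphi$ vanishing on $Z$. For $f\in\D_Z$ we have $\En(H_Bv_e,f)=\En_B(v_e,f|_B)=df(e)$. Hence $\nabla H_Bv_e$ is the projection of $\one_e$ onto $\nabla\D_Z$. The kernel of $F_Z$ and the transfer-current matrix of $T_{B,Z}$ therefore agree on real edges, and the transfer-current theorem \cite[Section~4.2]{LP} gives the first claim.

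Functions in $\D\cap C(\Vb)$ can take arbitrary values on $Z$. So adding a point to $Z$ replaces $\nabla\D_Z$ by a closed subspace of codimension one. By Theorem~\ref{thm:coupling}, $F_Z$ can be obtained from the FSF by deleting $|Z|-1$ edges. Each deletion adds one component.
\end{proof}

We always generate $T_{B,Z}$ by Wilson's algorithm rooted at $Z$, using independent reflected walks watched on $B$. The loop erasure added at each stage is called a \emph{branch}.

\paragraph{Lower bounds.}
Let $Z$ be a finite nonempty set of ideal vertices. A \textbf{$Z$-walk} is a reflected walk started at a vertex and stopped at $\tau_Z$. Two $Z$-walks $X,Y$ with lifetimes $\tau,\tau'$ \textbf{merge} if
\[
X[s,\tau)\cap Y[t,\tau')\cap V\ne\emptyset\qquad\text{for all }s<\tau,\ t<\tau'.
\]

\begin{remark}\label{rem:restart}
If $\xi\in\partial V$ is not ideal, then $\kappa(\xi)=1$ by Theorem~\ref{thm:walk}(b). If $\xi$ is ideal, then $\kappa(\xi)\ge k$ if and only if, for some starting vertices, with positive probability no two of $k$ independent $\{\xi\}$-walks merge. Indeed, on this event there are rational times, before the respective lifetimes, after which the walks share no vertex and stay in a prescribed neighborhood $U$ of $\xi$. Restarting at those times gives $k$ walks that, with positive probability, share no vertex and stay in $U$.
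\end{remark}

\begin{lemma}\label{lem:lower}
We have $N\ge\kappa(G)$. If some $\nu_{x,y}$ has infinite support, then $N=\infty$.
\end{lemma}

\begin{proof}
Let $Z$ be a finite nonempty set of ideal vertices, and choose integers $1\le k_\xi\le\kappa(\xi)$ for $\xi\in Z$. Apply Remark~\ref{rem:restart} in disjoint neighborhoods of the points of $Z$. We obtain $\sum_\xi k_\xi$ independent $Z$-walks that share no vertex with some probability $p>0$. Use them as the first walks for $T_{B,Z}$, where $B\subset V\cup Z$ contains their starting points. With probability at least $p$, their branches meet only in $Z$. All edges at $Z$ are virtual, so no two starting points are then joined by real edges. Letting $B\uparrow V\cup Z$, Lemma~\ref{lem:wiring} gives $N+|Z|-1\ge\sum_\xi k_\xi$. This proves the first claim.

Now suppose that $\nu_{x,y}$ has infinite support, and fix $m$. Choose disjoint open sets $U_1,\dots,U_m\subset\Vb$ of positive $\nu_{x,y}$-measure. Let $a_i,b_i\in U_i$ be given by Lemma~\ref{lem:local}, and take $Z=\{b_1,\dots,b_m\}$. Start the algorithm for $T_{B,Z}$ at $a_1,\dots,a_m$. With a positive probability that does not depend on $B$, the $i$th walk stays in $U_i$ until it hits $b_i$ and has infinite loop erasure, for every $i$. The branches are then disjoint, and each contains a virtual edge by Remark~\ref{rem:LE}. So no two of the $2m$ vertices $a_i,b_i$ are joined by real edges. Letting $B\uparrow V$ gives $N+m-1\ge2m$. Since $m$ is arbitrary, $N=\infty$.
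\end{proof}

\paragraph{The upper bound.}
Fix a finite nonempty set $Z$ of ideal vertices, a metric on $\Vb$, and an enumeration of $V$. A $Z$-walk visits vertices arbitrarily close to $Z$ before its lifetime $\tau$. We can therefore choose finite sets $W_j\subset V$ within distance $1/j$ of $Z$ such that
\begin{equation}\label{eq:W}
\PP_x(\tau_{W_j}<\tau)\ge1-2^{-j}\qquad\text{for the first $j$ vertices }x.
\end{equation}
Let $\sigma_n$ be the time of the $n$th arrival at a vertex of $W=\bigcup_jW_j$. By Borel--Cantelli, there are infinitely many such arrivals before $\tau$. There are only finitely many before any $s<\tau$, since $X[0,s]$ is compact and misses $Z$. Thus the $\sigma_n$ are stopping times with
\[
X_{\sigma_n}\in V,\qquad\sigma_n<\tau,\qquad\sigma_n\uparrow\tau.
\]

We use the following converse to the second moment method, which is due in essence to Salisbury \cite{Salisbury}.

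\begin{theorem}[Theorem 3.1 of \cite{LPS}]\label{thm:second}
Let $(\alpha_a)$ and $(\beta_b)$ be independent Markov chains on a countable set, with fixed initial states. Let $A$ be a set of states, and let $q>0$ be the probability that some state of $A$ is visited by both chains. There are weights $w(a,b,v)\ge0$ such that
\[
S=\sum_{a,b\ge0}\sum_{v\in A}w(a,b,v)\one_{\{\alpha_a=\beta_b=v\}}
\]
satisfies $0<\EE S^2<\infty$ and $q\le64(\EE S)^2/\EE S^2$.
\end{theorem}

The next lemma adapts \cite[Lemma~4.1]{LPS}. We need it uniformly over the finite networks, because the loop erasure of a $Z$-walk may be interrupted.

Let $X,Y$ be independent $Z$-walks, and use primes for the times associated with $Y$. Let $B_r\uparrow V\cup Z$ be finite sets containing $Z$ and both starting points. Let $\Lambda_r$ be the loop erasure of $X^{B_r}$ up to time $\tau$, and let $\Lambda_{r,n}$ be its longest initial segment contained in $X[0,\sigma_n]$. Write $I$ for the event that $X$ and $Y$ merge, and $M_{r,n}$ for the event that $Y$ hits $\Lambda_{r,n}$.

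\begin{lemma}\label{lem:merge}
We have $\displaystyle\lim_{n\to\infty}\limsup_{r\to\infty}\PP(I\setminus M_{r,n})=0$.
\end{lemma}

\begin{proof}
The events $M_{r,n}$ increase with $n$, so $p_n=\limsup_r\PP(I\setminus M_{r,n})$ decreases to a limit $p$. Let $\FF_n$ be generated by the two paths up to $\sigma_n$ and $\sigma_n'$. Fix $k$ and $\eps>0$, and put $P_r=I\setminus M_{r,k}$.

Choose $n>k$ so large that $I$ differs from an event of $\FF_n$ with probability less than $\eps$, and that with probability greater than $1-\eps$ neither $X[\sigma_n,\tau]$ nor $Y[\sigma'_n,\tau']$ meets $X[0,\sigma_k]$. On the latter event, $\Lambda_{r,k}$ is the longest initial segment inside $X[0,\sigma_k]$ of the loop erasure of $X^{B_r}$ up to $\sigma_n$, and $Y$ can hit it only before $\sigma_n'$. Hence for every $r$ there is $J_r\in\FF_n$ with $\PP(J_r\mathbin{\triangle}P_r)<2\eps$.

For finite $A\subset V$, let $I_A$ be the event that $X[\sigma_n,\tau)$ and $Y[\sigma_n',\tau')$ share a vertex of $A$. Choose $A$ with $\PP(I\setminus I_A)<\eps$. Then choose $n'>n$ such that $X$ visits $A$ during $[\sigma_{n'},\tau)$ with probability less than $\eps$. Take any $r$ with $A\subset B_r$.

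Condition on $\FF_n$. Let $s_0=\sigma_n$, and let $s_1<s_2<\cdots$ be the later arrival times of $X$ at vertices of $A$ before $\tau$. Define $s'_b$ in the same way for $Y$. The sequences $(X_{s_a})$ and $(Y_{s'_b})$, sent to a cemetery when these times run out, are independent Markov chains. If $\PP(I_A\mid\FF_n)>0$, let $S$ be the sum given by Theorem~\ref{thm:second}.

Suppose that $X_{s_a}=Y_{s'_b}=v\in A$. Let $(L_0,L_1,\dots)$ be the loop erasure of $X^{B_r}$ up to time $s_a$; it ends at $v$. Put
\[
j=\min\{l:L_l\in X[s_a,\tau)\},\qquad i=\min\{l:L_l\in Y[s'_b,\tau')\},
\]
and call $(a,b)$ \emph{good} if $i\le j$. Given the two pasts, the two futures are independent $Z$-walks from $v$. So $(a,b)$ is good with conditional probability at least $1/2$. The part $S'$ of $S$ coming from good pairs therefore satisfies $0\le S'\le S$ and $\EE[S'\mid\FF_n]\ge\frac12\EE[S\mid\FF_n]$. If $Q_r$ is the event that a good pair exists, Cauchy--Schwarz gives
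\[
\PP(Q_r\mid\FF_n)\ge2^{-8}\,\PP(I_A\mid\FF_n).
\]

For a good pair, $X$ never returns to $L_0,\dots,L_{j-1}$. Thus $(L_0,\dots,L_j)$ is an initial segment of $\Lambda_r$ that lies in $X[0,s_a]$ and is hit by $Y$. Consequently $\PP(Q_r\setminus M_{r,n'})<\eps$, and
\[
\PP(P_r\cap M_{r,n'})\ge\PP(J_r\cap Q_r)-3\eps\ge2^{-8}\PP(J_r\cap I_A)-3\eps\ge2^{-8}\PP(P_r)-4\eps.
\]
Since $I\setminus M_{r,n'}=P_r\setminus M_{r,n'}$, we obtain $p\le p_{n'}\le(1-2^{-8})p_k+4\eps$. Letting $\eps\to0$ and $k\to\infty$ gives $p=0$.
\end{proof}

\begin{lemma}\label{lem:atoms}
If $\kappa(\xi)=1$, then $\nu_{x,y}(\{\xi\})=0$ for all $x,y\in V$.
\end{lemma}

\begin{proof}
We may assume that $\xi$ is ideal, since otherwise it is a.s.\ not hit. Take $Z=\{\xi\}$, and let $\Pi_r$ be the path from $x$ to $y$ in the weighted spanning tree of $G_{B_r}$. Rooting Wilson's algorithm at $y$ and using Remark~\ref{rem:LE}, we find that
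\begin{equation}\label{eq:near}
\liminf_{r\to\infty}\PP(\Pi_r\cap U\ne\emptyset)\ge\nu_{x,y}(\{\xi\})
\end{equation}
for every neighborhood $U$ of $\xi$.

Now root the algorithm at $\xi$, and begin with walks $X$ from $x$ and $Y$ from $y$. These walks merge a.s.\ by Remark~\ref{rem:restart}. Given $\eps>0$, Lemma~\ref{lem:merge} provides $n$ with $\PP(M_{r,n})>1-\eps$ for all large $r$. Let $t$ be the supremum of the times at which $Y$ is in $X[0,\sigma_n]$, and let $s$ be the supremum of the times at which $X$ is in $Y[0,t]$, with $\sup\emptyset=0$. Both walks converge to $\xi$, so $t<\tau'$ and $s<\tau$. The compact set $C=X[0,s]\cup Y[0,t]$ thus misses $\xi$, and it does not depend on $r$.

On $M_{r,n}$, the walk $Y$ first hits $\Lambda_r$ by time $t$, at some vertex $v$. The part of $\Lambda_r$ up to $v$ is visited by $X$ no later than its last visit to $v$. Hence $\Pi_r\subset C$. Choose $U$ with $\PP(C\cap U\ne\emptyset)<\eps$. Then \eqref{eq:near} gives $\nu_{x,y}(\{\xi\})\le2\eps$.
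\end{proof}

\begin{lemma}\label{lem:upper}
Let $Z$ be a finite nonempty set of ideal vertices that carries every exit measure. Then $N+|Z|-1\le\sum_{\xi\in Z}\kappa(\xi)$.
\end{lemma}

\begin{proof}
The loop erasure $\gamma$ of a $Z$-walk $X$ is infinite. An interruption would occur in $\Vb\setminus Z$, so by Lemma~\ref{lem:local} there is a.s.\ none. Thus $t_k\uparrow\tau$, and $\gamma$ converges to a point of $Z$. In particular, $\gamma$ leaves $X[0,\sigma_n]$ after finitely many steps. By Remark~\ref{rem:LE}, $\Lambda_{r,n}\subset\gamma$ for all large $r$. Lemma~\ref{lem:merge} and Fatou's lemma now show that
\begin{equation}\label{eq:hit}
\text{a.s., if an independent $Z$-walk merges with $X$, then it hits $\gamma$.}
\end{equation}

We may assume that $K=1+\sum_{\xi\in Z}\kappa(\xi)$ is finite. Let $x_1,\dots,x_K$ be distinct vertices. By Lemma~\ref{lem:wiring}, it suffices to prove that a.s.\ two of them are connected in $F_Z$. Take independent $Z$-walks $X^i$ from $x_i$, with lifetimes $\tau^i$ and loop erasures $\gamma^i$. For some $\xi\in Z$, more than $\kappa(\xi)$ of them end at $\xi$. So a.s.\ two of them merge, by Remark~\ref{rem:restart}. By \eqref{eq:hit}, there is a least $j$ such that $X^j$ hits $\Gamma=\gamma^1\cup\dots\cup\gamma^{j-1}$.

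Use these walks, in order, to start the algorithm for $T_{B_r,Z}$. We claim that for each $i<j$, each $k$, and each neighborhood $U$ of $Z$, the following holds for all large $r$:
\begin{equation}\label{eq:branch}
\text{the $i$th branch begins with $\gamma^i_0,\dots,\gamma^i_k$ along real edges, and lies in $\gamma^i\cup U$.}
\end{equation}
We use induction on $i$. Increase $k$ so that $X^i[t_k,\tau^i]\subset U$. The compact set $X^i[0,t_k]$ misses a neighborhood of $Z$, and it misses $\gamma^1,\dots,\gamma^{i-1}$ by the minimality of $j$. By induction, it misses all earlier branches for large $r$. The algorithm therefore stops $X^i$ after time $t_k$, and Remark~\ref{rem:LE} gives \eqref{eq:branch}.

Since $\Gamma$ accumulates only in $Z$, the walk $X^j$ first hits $\Gamma$ at some time $\theta<\tau^j$ and some vertex $v\in\gamma^i$, with $i<j$. The set $X^j[0,\theta]$ misses a neighborhood of $Z$. So by \eqref{eq:branch}, for large $r$ the algorithm stops $X^j$ exactly at $\theta$, and $v$ is joined to $x_i$ by real edges. Moreover, $\LE(X^j[0,\theta])$ is a.s.\ finite. Otherwise it would converge to a point outside $Z$, whereas $\theta$ is the hitting time of $v$, and $\nu_{x_j,u}(\partial V\setminus Z)=0$ for each of the countably many vertices $u$. Hence $x_j$ is also joined to $v$ by real edges for large $r$.

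The probability that two of $x_1,\dots,x_K$ are joined by real edges of $T_{B_r,Z}$ thus tends to one, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
A measure that is not purely atomic has infinite support, so Lemma~\ref{lem:lower} gives the second assertion. Suppose that all exit measures are purely atomic. By the same lemma, it remains to show that $N\le\kappa(G)$ when $\kappa(G)<\infty$. In this case $Z=\{\xi:\kappa(\xi)\ge2\}$ is a finite set of ideal vertices, and it carries every exit measure by Lemma~\ref{lem:atoms}. If $Z\neq\emptyset$, apply Lemma~\ref{lem:upper}. If $Z=\emptyset$, then every $\gamma^{x,y}$ is a.s.\ finite. The path from $x$ to $y$ in $T_{B,\{y\}}$ then consists of real edges with probability tending to one as $B\uparrow V$, so $N=1$.
\end{proof}

\paragraph{Harmonic functions.}
The first part of the next lemma is modeled on the wired result in \cite[Section~9]{BLPS}.

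\begin{lemma}\label{lem:harmonic}
For every $\xi\in\partial V$ we have $\dim\HH(\xi)\le\kappa(\xi)$, with equality if $\kappa(\xi)<\infty$. The sum of the spaces $\HH(\xi)$ is direct modulo constants.
\end{lemma}

\begin{proof}
An $A$-potential is also an $A'$-potential for $A'\supset A$, so $\HH(\xi)$ is a vector space. Let $h=\lim h_j\in\HH(\xi)$ as in Definition~\ref{def:main}, with $|h_j|\le C$. Let $\sigma$ be a finite stopping time with $X_\sigma$ in a fixed countable subset of $V^*$. Theorem~\ref{thm:walk}(c) and the strong Markov property give $|h_j(x)-\EE_xh_j(X_\sigma)|\le2C\,\PP_x(\tau_{A_j}<\sigma)$. Since $X[0,\sigma]$ is compact, it follows that
\begin{equation}\label{eq:mean}
\limsup_{j\to\infty}\bigl|h(x)-\EE_xh_j(X_\sigma)\bigr|\le2C\,\PP_x(\tau_\xi\le\sigma).
\end{equation}
If $\xi$ is not ideal, taking $\sigma=\tau_y$ shows that $h$ is constant. From now on let $\xi$ be ideal, and define $W_j$ and $\sigma_n$ for $Z=\{\xi\}$.

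By \eqref{eq:mean}, $h(x)=\EE_xh(X_\sigma)$ whenever $\sigma<\tau_\xi$ and $X_\sigma\in V$. Hence $h(X_{\sigma_n})$ is a bounded martingale, with a limit $h_\infty$ satisfying $\EE_xh_\infty=h(x)$. Adding a finite set $A\subset V$ to $W$ gives another martingale with the same limit. Apply Doob's inequality to it and let $A\uparrow V$. This gives
\[
\EE_x\sup\bigl\{(h(X_t)-h(X_{\sigma_n}))^2:\ \sigma_n\le t<\tau_\xi,\ X_t\in V\bigr\}\le4\,\EE_x\bigl(h_\infty-h(X_{\sigma_n})\bigr)^2\longrightarrow0.
\]
So a.s.\ $h(X_t)\to h_\infty$ as $t\uparrow\tau_\xi$ through all times spent in $V$. In particular, two walks that merge have the same limit.

Suppose that the coordinates of $\mathbf h:V\to\RR^k$ are linearly independent elements of $\HH(\xi)$. The vectors $\mathbf h(x)=\EE_x\mathbf h_\infty$ span $\RR^k$. The supports of the laws of $\mathbf h_\infty$ under $\PP_x$, $x\in V$, therefore contain at least $k$ distinct points between them. With positive probability, $k$ suitably started independent walks have distinct limits, and then no two merge. By Remark~\ref{rem:restart}, $\kappa(\xi)\ge k$.

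Conversely, let $k=\kappa(\xi)<\infty$ and $0<\eps<1/(2k)$. The event that no two of $k$ walks merge is unchanged if initial segments are removed. L\'evy's zero--one law at the times $\sigma_n$ thus provides starting vertices $x_1,\dots,x_k$ from which it has probability at least $1-\eps$. Let $u_i(x)$ be the probability that independent $\{\xi\}$-walks from $x$ and $x_i$ merge. By the strong Markov property and \eqref{eq:W},
\[
|u_i(x)-H_{W_j}u_i(x)|\le\PP_x(\tau_{W_j}>\tau_\xi)\longrightarrow0,
\]
so $u_i\in\HH(\xi)$. Among any $k+1$ independent $\{\xi\}$-walks, a.s.\ two merge. Hence $\sum_iu_i\ge1-\eps$ everywhere. Also $u_i(x_l)\le\eps$ for $i\ne l$, and so $u_l(x_l)\ge1-k\eps$. The matrix $(u_i(x_l))$ is strictly diagonally dominant, which proves that $\dim\HH(\xi)\ge k$.

Finally, suppose that $\sum_\eta f_\eta$ is constant, where $f_\eta\in\HH(\eta)$ and $\eta$ ranges over a finite set of ideal vertices containing $\xi$. For $\eta\ne\xi$, apply \eqref{eq:mean} to $f_\eta$ with $\sigma=\tau_\xi$, along a subsequence on which the values of the approximating potentials at $\xi$ converge. This gives constants $a_\eta$ and $C_\eta$ such that $|f_\eta(x)-a_\eta|\le C_\eta\PP_x(\tau_\eta<\tau_\xi)$ for all $x\in V$. Therefore
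\[
\EE_x|f_\eta(X_{\sigma_n})-a_\eta|\le C_\eta\,\PP_x\bigl(\eta\in X[\sigma_n,\tau_\xi]\bigr)\longrightarrow0.
\]
It follows that $f_\xi(x)=\lim_n\EE_xf_\xi(X_{\sigma_n})$ does not depend on $x$. The same argument applies to each summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Lemma~\ref{lem:harmonic}, $\dim\HH=1+\sum_\xi(\dim\HH(\xi)-1)\le\kappa(G)$, with equality if $\kappa(G)<\infty$. Part (i) gives $\kappa(G)\le N$, with equality if $N<\infty$.
\end{proof}

\section{Applications}\label{sec:applications}
\paragraph{One tree or infinitely many.}
Let $(Y_n)$ be the ordinary network random walk started at $o$. Following Benjamini and Curien \cite{BC}, call a random rooted network $(G,o)$ \textbf{stationary} if $(G,Y_1)$ and $(G,o)$ have the same law up to rooted isomorphism.

\begin{corollary}\label{cor:stationary}
On every stationary random network, a.s.\ $N\in\{1,\infty\}$. In particular, $N\in\{1,\infty\}$ on every transitive or quasi-transitive network.
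\end{corollary}

\begin{proof}
For $h:V\to\RR$ put
\[
v_h(x)=\sum_y\frac{c(x,y)}{\pi(x)}\bigl(h(y)-h(x)\bigr)^2,\qquad
\Phi(G,x)=\sup\{v_h(x):h\in\HH,\ \|h\|_\infty\le1\}.
\]
The space $\HH$ does not depend on the base point, so $\Phi$ is an isomorphism invariant of $(G,x)$. It is universally measurable. Indeed, after labeling the vertices by integers, the conditions on $(G,(A_j),(h_j))$ in Definition~\ref{def:main} are Borel, so the sets $\{\Phi>t\}$ are analytic. Thus $\Phi(G,Y_n)$ has the same law for every $n$.

Fix a network with $N<\infty$. By Theorem~\ref{thm:main}, $\HH$ has a basis $h_1,\dots,h_N$, and so $\Phi(G,\cdot)\le C(G)\sum_iv_{h_i}$. Each $h_i(Y_n)$ is a bounded martingale, whence $\sum_nv_{h_i}(Y_n)<\infty$ a.s. Therefore $\Phi(G,Y_n)\to0$ a.s.\ on $\{N<\infty\}$. This event does not depend on the root, so stationarity forces $\Phi(G,Y_n)=0$ on it, a.s.\ for every $n$. The walk reaches each vertex with positive probability. Hence every $h\in\HH$ is constant, and $N=\dim\HH=1$.

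On a quasi-transitive network, the orbit of $Y_n$ is a finite irreducible Markov chain. Choosing the orbit of $o$ from its stationary law makes $(G,o)$ stationary.
\end{proof}

Corollary~\ref{cor:stationary} answers \cite[Question~15.6]{BLPS}, which is also \cite[Question~10.29]{LP}. It requires neither unimodularity nor a moment condition. It contains the dichotomy of \cite[Theorem~1.10]{HN}, since a unimodular random network with $\EE\pi(o)<\infty$ becomes stationary after biasing by $\pi(o)$. For the space of all bounded harmonic functions on a stationary random graph, the corresponding alternative between dimension one and infinite dimension is in Carrasco Piaggio and Lessa \cite{CL}.

\paragraph{Planar graphs.}
The same dichotomy can hold without any homogeneity. Call a graph \emph{packable} if it is a subgraph of the tangency graph of a disc packing in the sphere. Every planar graph of bounded degree is packable \cite{BS}, whatever its space of ends.

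\begin{corollary}\label{cor:planar}
If $G$ has no ideal vertex, then $N\in\{1,\infty\}$. This applies to every packable network with $\sup_x\pi(x)<\infty$.
\end{corollary}

\begin{proof}
Without ideal vertices $\kappa(G)=1$, which gives the first claim. For the second we use the length--area estimate familiar from \cite{BS}. Suppose that $\xi$ is ideal. A pointwise convergent sequence of bounded energy converges weakly in $\D$, so its values at $\xi$ converge to the value of its limit.

Let $z(v)\in\RR^3$ and $r_v$ be the center and radius of the disc of $v$. Since $\sum_vr_v^2<\infty$ and $\pi$ is bounded, the coordinates of $z$ lie in $\D$. Put $p=z(\xi)$ and $\phi_\delta(q)=(1-|q-p|/\delta)_+$ for $0<\delta<1$. Approximating $z$ by functions with coordinates in $\D\cap C(\Vb)$ shows that $(\phi_\delta\circ z)(\xi)=\phi_\delta(p)=1$.

Let $\omega_v$ be the oscillation of $\phi_\delta$ on the disc of $v$. Then $\omega_v\le2\min(r_v/\delta,1)$. If $\omega_v>0$, the part of this disc within distance $3\delta$ of $p$ has area at least a constant times $\min(r_v,\delta)^2$. So $\sum_v\omega_v^2$ is bounded uniformly in $\delta$. By tangency, $\En(\phi_\delta\circ z,\phi_\delta\circ z)\le2\sum_v\pi(v)\omega_v^2$ is bounded too. As $\delta\to0$, the functions $\phi_\delta\circ z$ converge pointwise to a function supported on at most one vertex. That function vanishes at $\xi$, a contradiction.
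\end{proof}

\paragraph{Countable boundaries.}
When the boundary is small, the atomicity condition holds automatically.

\begin{corollary}\label{cor:countable}
If the reflected walk a.s.\ visits $\partial V$ only within a fixed countable set, then $N=\kappa(G)$.
\end{corollary}

\begin{proof}
That set carries every exit measure, so Theorem~\ref{thm:main}(i) applies.
\end{proof}

Suppose, for example, that $G$ is transient and that the two forests agree. Then every harmonic function in $\D$ is constant \cite[Theorem~7.3]{BLPS}, so each $g_x$ is a constant plus a limit in $\D$ of finitely supported functions. Up to a set of capacity zero, $\partial V$ is therefore a single point $\xi$. The $\{\xi\}$-walk is the ordinary random walk, and we recover the formula of \cite[Theorem~9.4]{BLPS}.

\paragraph{Two examples.}
The first shows that every finite value occurs, and that reflection is needed to detect it. On the product of a ray and the complete graph $K_k$, give conductance $4^n$ to the edges between levels $n$ and $n+1$, and conductance $1$ to the edges within a level. A function of finite energy converges along each of the $k$ rays, and the $k$ limits agree. So $\partial V$ is one point. The ordinary walk changes rays finitely often, and with positive probability it never does. Hence $N=k$. Now attach a binary tree at each vertex $v$, with all conductances equal to $\pi(v)$. The new edges are bridges, so we still have $N=k$. The ordinary walk, however, is now a.s.\ lost in one of the attached trees, and the bounded harmonic functions form a space of infinite dimension.

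The second shows that the atomicity condition cannot be dropped. Take the product of a regular tree and a finite connected graph, with conductance $w$ inside each copy of the finite graph and conductance $1$ elsewhere. Remove the copies lying over a ball of radius $n$ in the tree. The indicators of the remaining components lie in the span of $1$ and the $g_x$, so they are continuous on $\Vb$, and one of them equals $1$ at a given $\xi\in\partial V$. As $n\to\infty$, these indicators have bounded energy and tend to zero pointwise. Hence $\xi$ is not ideal, and $\kappa(G)=1$ for every $w$. Yet for a suitable tree and finite graph, $N=\infty$ when $w\le1$ and $N=1$ when $w$ is large; see \cite{PT} and \cite[Theorem~1.3]{ABIT}. Both alternatives of Theorem~\ref{thm:main}(i) thus occur on a single graph.

\end{document}
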